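# A de Finetti theorem for all fermionic states, and the conjectures of Carlen–Lieb–Reuvers and Yang

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced density matrices of every $N$-fermion state are close, in Hilbert–Schmidt norm, to those of a mixture of quasi-free states. No symmetry is assumed. The error is independent of the number of modes, and its order in $N$ is optimal. We also prove the conjecture of Carlen, Lieb and Reuvers that Slater determinants minimize the entropy of the two-particle density matrix, for all $N$, and its $k$-particle version for $N\ge N_0(k)$. Finally, we prove Yang's 1963 conjecture that the pairing state maximizes the largest eigenvalue of the $k$-particle density matrix, whenever the numbers of particles and of holes are at least $N_0(k)$.

## 1. Results

Let $\mathfrak h$ be a separable Hilbert space of dimension $d\le\infty$, with orthonormal basis $(u_i)$. The wedge products $u_I$ form an orthonormal basis of the Fock space $\mathcal F=\bigoplus_k\Lambda^k\mathfrak h$. For $\varphi\in\Lambda^k\mathfrak h$, let $a^*(\varphi)$ be exterior multiplication by $\varphi$ and let $a(\varphi)$ be its adjoint. Put $a_i=a(u_i)$ and $\mathcal N=\sum a_i^*a_i$.

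The $k$-particle density matrix of a state $\rho$ is the operator on $\Lambda^k\mathfrak h$ given by
$$\langle\varphi,\Gamma^{(k)}_\rho\varphi\rangle=\rho\big(a^*(\varphi)a(\varphi)\big).$$
For an $N$-particle state it has trace $\binom Nk$, and $\gamma_k=\Gamma^{(k)}_\rho/\binom Nk$ is the $k$-particle marginal. For an operator $A$ on $\Lambda^k\mathfrak h$ put $\hat A=\sum A_{IJ}\,a^*(u_I)a(u_J)$, so that $\rho(\hat A)=\operatorname{Tr}A\Gamma_\rho^{(k)}$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. A Slater determinant has $\|\Gamma^{(k)}\|_2^2=\binom Nk$, so the natural scale of this norm is $N^{k/2}$.

A state is *quasi-free* if it is even and obeys Wick's rule [1]. It may be mixed and may have BCS pairing. Let $\mathcal Q_N$ be the set of quasi-free states with $\omega(\mathcal N)=N$.

### The de Finetti theorem

**Theorem 1.** There are constants $C_k,c_k>0$, depending only on $k$, with the following properties.

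**(a)** For every $N$-particle state $\rho$ there is a finitely supported probability measure $\mu$ on $\mathcal Q_N$ such that
$$\Big\|\Gamma_\rho^{(k)}-\int\Gamma_\omega^{(k)}\,d\mu(\omega)\Big\|_2\le C_kN^{(k-1)/2}\qquad(1\le k\le N).\tag{1}$$

**(b)** For $k\ge2$, $N\ge2k$ and $d\ge 2N$, there is a state $\rho$ for which the left side is at least $c_kN^{(k-1)/2}$ for every mixture of quasi-free states.

**(c)** If $d=\infty$, then for every finitely supported $\mu$ on $\mathcal Q_N$ there is an $N$-particle state $\rho$ satisfying (1).

Parts (a) and (c) describe the set of $N$-representable density matrices up to $O(N^{-1/2})$ times its natural scale. Equivalently, for $d=\infty$, minimizing over $\mathcal Q_N$ gives the $N$-particle ground state energy of every self-adjoint $\hat A$ up to $C_kN^{(k-1)/2}\|A\|_2$.

Crismale and Fidaleo [6] proved that states of the CAR algebra invariant under permutations of the modes are mixtures of product states. Finite versions assume symmetry between modes [12] or between replicas [3]. For bosons, Jeronimo, Wu and Xu [11] obtained a dimension-free Hilbert–Schmidt theorem.

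The closest fermionic result is due to Parekh [14]. He showed that the quartic moments of any state on $d$ modes are within $O(\sqrt d)$ of those of a Gaussian mixture. Theorem 1 has no dependence on $d$, respects the mean particle number, and treats all orders with one measure. Section 3.3 extends Parekh's bound to all orders and recovers the representation theorem of [6].

### The Carlen–Lieb–Reuvers conjecture

Carlen, Lieb and Reuvers [4, Conjectures 2.4 and 2.5] conjectured for $k=2$, and Reuvers [15] for all $k$, that every $N$-particle state satisfies
$$\|\Gamma^{(k)}_\rho\|_2^2\le\binom Nk,\qquad -\operatorname{Tr}\gamma_k\log\gamma_k\ge\log\binom Nk.\tag{2}$$
The first inequality implies the second by Jensen's inequality. The best previous bounds were $\|\Gamma^{(2)}\|_2^2\le\frac54N^2$, by Christiansen [5], and $\|\Gamma^{(k)}\|_2^2\le C_kN^k$, by Visconti [17].

**Theorem 2.**

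**(a)** For $k=2$, both inequalities (2) hold for all $N\ge2$.

**(b)** For every $k\ge 2$ there is $N_0(k)$ such that both hold for all $N\ge N_0(k)$.

In (a) with $N\ge3$, and in (b), equality holds only for Slater determinants.

**(c)** For all $1\le k\le N$, one has $\|\Gamma^{(k)}_\rho\|_2^2\le\sqrt{8k}\,\binom Nk$. Thus the entropy bound in (2) always holds up to $\frac12\log(8k)$.

### Yang's conjecture

For even $d$ put $\eta=\sum_{i\le d/2}u_{2i-1}\wedge u_{2i}$. For even $k$, $N$ and $d$, Yang [19] conjectured that the normalized pairing state $\eta^{N/2}$ maximizes $\|\Gamma^{(k)}\|_{\rm op}$; see [13, 4, 15]. This is also the problem of the best constant in $\|\varphi\wedge\beta\|\le C\|\varphi\|\|\beta\|$.

Yang proved the case $k=2$ [18]. For larger $k$, Bell [2] and Yang [19] obtained the order $N^{\lfloor k/2\rfloor}$, with non-optimal constants. Luo [13] treated forms of a special paired type.

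**Theorem 3.**

**(a)** For every even $k$ there is $N_0(k)$ such that, for even $N$ and even finite $d$ with $N\ge N_0(k)$ and $d-N\ge N_0(k)$,
$$\max_\rho\|\Gamma^{(k)}_\rho\|_{\rm op}=\binom{N/2}{k/2}\binom{(d-N+k)/2}{k/2}\Big/\binom{d/2}{k/2}.\tag{3}$$
The pairing state attains the maximum. In particular, $\binom{N/2}{k/2}$ is the optimal dimension-free bound for even $N\ge N_0(k)$.

**(b)** For every $k$, even or odd, put $j=\lfloor k/2\rfloor$. The supremum of $\|\Gamma^{(k)}_\rho\|_{\rm op}$ over all dimensions and all $N$-particle states is
$$\frac{(N/2)^j}{j!}\big(1+O_k(N^{-1/2})\big).$$

We do not compute the thresholds $N_0(k)$. We leave open the exact conjectures below these thresholds, and the exact eigenvalue bound for odd parities.

### Methods

For Theorem 1 we tilt an eigenvector by $e^{B/2}$, where the quadratic operator $B$ maximizes a penalized log-Laplace transform. Second-order optimality makes the tilted vector nearly quasi-free. First-order optimality shows that the associated quasi-free state is invariant under conjugation by the tilt, so the tilt costs no energy.

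Rounding an eigenvector through optimality conditions is an idea used in [11, 14], where an overlap is maximized. Reducing covariances by tilting is familiar in classical probability [9]. Our estimate for odd polynomials uses the anticommutator idea of Bell [2] and Christiansen [5].

Theorems 2(b) and 3(b) are deduced from Theorem 1. The other parts use Delsarte's inequalities for the Johnson scheme [7], which were applied to Majorana monomials in [10]. We apply them to partial contractions of a Hamiltonian with a wave function, and to a form together with its particle–hole dual.

Throughout, constants $C$ depend only on the degrees involved, never on $N$ or $d$.

## 2. Wick polynomials

In this section $d<\infty$. Let $\mathcal V=\operatorname{span}\{a_i,a_i^*\}$, with inner product defined by $\langle x,y\rangle 1=\{x^*,y\}$. The elements $a_i,a_i^*$ are orthonormal, and the operator norm of $x\in\mathcal V$ is at most its Hilbert norm. Fix also a self-adjoint orthonormal basis $e_1,\dots,e_{2d}$, so that $\{e_i,e_j\}=\delta_{ij}$.

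The *covariance* $S$ of a state $\rho$ is defined by $\langle x,Sy\rangle=\rho([x^*,y])$. It satisfies $\|S\|\le1$ and is an imaginary antisymmetric matrix in the basis $(e_i)$. Exactly one quasi-free state has covariance $S$.

Let $\mathfrak q$ be the real span of the operators $\mathrm i e_ie_j$, $i<j$. The map $X\mapsto\operatorname{ad}X=[X,\cdot\,]|_{\mathcal V}$ is a bijection from $\mathfrak q$ onto the imaginary antisymmetric matrices, and
$$\rho(X)=-\tfrac14\operatorname{Tr}(S\operatorname{ad}X),\qquad X\in\mathfrak q.\tag{4}$$

The vacuum $\omega_0$ has covariance $S_0=\operatorname{ad}\mathcal N$. For a quasi-free state $\omega$ with covariance $S$, define the 2-form $m(x,y)=\omega(xy)-\omega_0(xy)$. Apply (4) to $\mathcal N-d/2$ and use $\operatorname{Tr}S^2\le2d=\operatorname{Tr}S_0^2$. This gives
$$\|m\|^2=\tfrac18\|S-S_0\|_2^2\le\omega(\mathcal N).\tag{5}$$

Wick ordering with respect to $\omega$ is the linear bijection $W_\omega:\Lambda\mathcal V\to B(\mathcal F)$ defined by $W_\omega(1)=1$ and
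$$W_\omega(x\wedge f)=xW_\omega(f)-W_\omega(\iota_{\omega(x\,\cdot)}f).\tag{6}$$
Here $\iota$ denotes contraction with a linear functional. The map $W_0=W_{\omega_0}$ is normal ordering. Hence $\hat A=W_0(h)$ for some $h\in\Lambda^{2k}\mathcal V$ with $\|h\|=\|A\|_2$.

We use the following standard rules of Wick calculus (see [8]), for $f\in\Lambda^r\mathcal V$.

- $\omega(W_\omega(f))=0$ if $r\ge1$.
- $W_\omega(f)^*=W_\omega(f^*)$, where $(x_1\wedge\dots\wedge x_r)^*=x_r^*\wedge\dots\wedge x_1^*$.
- $xW_\omega(f)-(-1)^rW_\omega(f)x=W_\omega(\iota_{\{x,\cdot\}}f)$.
- One passes from $W_0$ to $W_\omega$ by summing over contractions of pairs with $m$.

By the last rule and (5), every $h\in\Lambda^{2k}\mathcal V$ satisfies
$$W_0(h)=\omega(W_0(h))+\sum_{j=1}^kW_\omega(h_j),\qquad h_j\in\Lambda^{2j}\mathcal V,\quad\|h_j\|\le C\,\omega(\mathcal N)^{(k-j)/2}\|h\|.\tag{7}$$

The next lemma shows that an improved bound in degree two propagates to every degree.

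**Lemma 4.** Let $n\ge1$, let $\omega$ be quasi-free with $\omega(\mathcal N)\le n$, and let $\phi\in\mathcal F$ have norm at most $1$ and at most $n$ particles. Put
$$\kappa_r=\sup\{\|W_\omega(f)\phi\|:f\in\Lambda^r\mathcal V,\ \|f\|\le1\}.$$
Then $\kappa_r\le C_rn^{\lfloor r/2\rfloor/2}$ for all $r$, and
$$\kappa_r\le C_r(1+\kappa_2)\,n^{(\lfloor r/2\rfloor-1)/2}\qquad(r\ge2).$$

*Proof.* For an operator $X$ of parity $(-1)^r$, put $D_iX=e_iX-(-1)^rXe_i$. Let $D_I$ be the ordered product of the $D_i$ with $i\in I$. We claim that
$$(-1)^rXX^*=\sum_I(-1)^{|I|}(D_IX)^*D_IX.\tag{8}$$
For monomials $e_J,e_K$ of parity $(-1)^r$, the product $(D_Ie_J)^*D_Ie_K$ equals $2^{|I|}e_J^*e_K$ if $I\subset J\cap K$, and vanishes otherwise. Summing with signs gives $(-1)^{|J\cap K|}e_J^*e_K=(-1)^re_Ke_J^*$. This proves (8).

Write $W=W_\omega$ and $\kappa_{<r}=\max_{j<r}\kappa_j$. We have $D_IW(f)=W(\iota_If)$, where $\iota_I$ contracts with the $e_i$, $i\in I$. Also $\sum_I\|\iota_If\|^2=2^r\|f\|^2$. So (8) gives
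$$\Big|\,\|W(f)\phi\|^2-(-1)^r\|W(f^*)\phi\|^2\Big|\le2^r\kappa_{<r}^2\|f\|^2.\tag{9}$$
For odd $r$ this yields $\kappa_r\le C\kappa_{<r}$.

Let $r\ge2$ be even. Suppose first that every monomial of $f$ contains a creation operator. Then $f=\sum a_i^*\wedge f_i$ with $\sum\|f_i\|^2=\|f\|^2$, and (6) gives
$$W(f)\phi=\sum_ia_i^*W(f_i)\phi-W\Big(\sum_i\iota_{\omega(a_i^*\,\cdot)}f_i\Big)\phi.$$
The first sum has at most $n+r$ particles. Pair it with a vector $\chi$ having at most $n+r$ particles, and use $\sum\|a_i\chi\|^2\le(n+r)\|\chi\|^2$. This bounds its norm by $\sqrt{n+r}\,\kappa_{r-1}\|f\|$. The functional $\omega(a_i^*\,\cdot)$ has norm at most $\omega(a_i^*a_i)^{1/2}$. By Cauchy–Schwarz, the second term therefore has norm at most $\sqrt n\,\kappa_{r-2}\|f\|$.

If $f$ contains only annihilation operators, apply this bound to $f^*$ and use (9). Every $f$ is an orthogonal sum of these two types, so $\kappa_r\le C\sqrt n\,\kappa_{<r}$ for even $r$. Since $\kappa_0,\kappa_1\le1$, both assertions follow by induction. ∎

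Taking $\omega=\omega_0$ recovers the bound of [17] for $N$-particle states:
$$\|\Gamma^{(k)}_\rho\|_2\le C_kN^{k/2}.\tag{10}$$

## 3. Proof of the de Finetti theorem

### 3.1 The optimal tilt

**Proposition 5.** Let $d<\infty$ and $N\ge1$, and let $\Psi\in\Lambda^N\mathfrak h$ be a unit vector. There are $\omega\in\mathcal Q_N$ and $\Phi\in\mathcal F$ with $\langle\Phi,\Psi\rangle=1$ such that, for all $k\ge1$ and $h\in\Lambda^{2k}\mathcal V$,
$$|\langle\Phi,W_0(h)\Psi\rangle-\omega(W_0(h))|\le C_kN^{(k-1)/2}\|h\|.$$

*Proof.* **Step 1: optimality conditions.** Choose $B\in\mathfrak q$ maximizing
$$\log\langle\Psi,e^B\Psi\rangle-\operatorname{Tr}_{\mathcal V}e^{b},\qquad b=\operatorname{ad}B.$$
A maximizer exists. Indeed, the first term grows at most linearly, while $\operatorname{Tr}e^b\ge e^{\|b\|}$ because the spectrum of $b$ is symmetric.

Put $G=e^{B/2}$ and $g=e^{b/2}$, so that $GxG^{-1}=gx$ for $x\in\mathcal V$. Put $\psi=G\Psi/\|G\Psi\|$. Let $S$ be the covariance of $\psi$, and let $\omega$ be the quasi-free state with covariance $S$.

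Let $X\in\mathfrak q$ and $\xi=\operatorname{ad}X$. By the polar decomposition of the complex spin group, $e^{tX/2}G=Ue^{B_t/2}$ with $U$ unitary and $B_t\in\mathfrak q$. Thus $Ge^{tX}G=e^{B_t}$. Comparing $B$ with $B_t$ gives
$$\log\langle\psi,e^{tX}\psi\rangle\le\operatorname{Tr}\big(e^b(e^{t\xi}-1)\big)\qquad(t\in\mathbb R),\tag{11}$$
with equality at $t=0$.

The first derivatives at $0$ therefore agree. Since $\cosh b$ is a symmetric matrix and $\xi$ is antisymmetric, (4) gives $-\frac14\operatorname{Tr}S\xi=\operatorname{Tr}(\xi\sinh b)$ for every $\xi$. Hence
$$S=-4\sinh b.\tag{12}$$
In particular $\|b\|\le\frac14$, and $g$ commutes with $S$.

The second derivatives in (11) give $\operatorname{Var}_\psi(X)\le e^{1/4}\|\xi\|_2^2$. We have $X-\langle\psi,X\psi\rangle=W_\omega(f)$ for a self-adjoint $f\in\Lambda^2\mathcal V$ with $2\|f\|^2=\|\xi\|_2^2$, and every self-adjoint $f$ arises in this way. Taking real and imaginary parts, we obtain
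$$\langle\psi,W_\omega(f)\psi\rangle=0,\qquad\|W_\omega(f)\psi\|\le C\|f\|\qquad(f\in\Lambda^2\mathcal V).\tag{13}$$

**Step 2: invariance.** In the basis $(e_i)$ we have $g^{\mathsf T}g=1$ and $\omega(e_ie_j)=\frac12(1+S)_{ij}$. Since $g$ commutes with $S$, it preserves the two-point function of $\omega$. So (6) gives
$$GW_\omega(f)G^{-1}=W_\omega(g^{\wedge r}f),\qquad f\in\Lambda^r\mathcal V.$$
Put $\Phi=G^2\Psi/\|G\Psi\|^2$. Then $\langle\Phi,\Psi\rangle=1$ and
$$\langle\Phi,W_\omega(f)\Psi\rangle=\langle\psi,W_\omega(g^{\wedge r}f)\psi\rangle.\tag{14}$$
The operator $\mathcal N-\omega(\mathcal N)$ is a Wick polynomial of degree two. By (13) and (14),
$$\omega(\mathcal N)=\langle\Phi,\mathcal N\Psi\rangle=N.$$

**Step 3: the particle number of $\psi$.** By Step 2, $G\mathcal NG^{-1}-\mathcal N=W_\omega(f_0)$ for some $f_0\in\Lambda^2\mathcal V$. Its adjoint action on $\mathcal V$ is
$$gS_0g^{-1}-S_0=g(S_0-S)g^{-1}-(S_0-S).$$
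Hence $\|f_0\|\le C\sqrt N$ by (5). Since $G\mathcal NG^{-1}\psi=N\psi$, we have $(N-\mathcal N)\psi=W_\omega(f_0)\psi$.

Let $\psi_q$ be the $q$-particle component of $\psi$. For $q\ge N+2$, Lemma 4 gives
$$(q-N)\|\psi_q\|\le C\sqrt{qN}\max_{|q'-q|\le2}\|\psi_{q'}\|.$$
So there is an absolute constant $K\ge1$ such that $\|\psi_q\|\le\frac12\max_{q'\ge q-2}\|\psi_{q'}\|$ for $q\ge KN$. Iterating gives $\|\psi_q\|\le2^{-q/4}$ for $q\ge2KN$.

**Step 4: conclusion.** Put $\phi=\sum_{q\le2KN}\psi_q$. For $f\in\Lambda^r\mathcal V$, Lemma 4 gives
$$\|W_\omega(f)(\psi-\phi)\|\le C\sum_{q>2KN}q^{r/4}2^{-q/4}\|f\|\le C\|f\|.$$
Together with (13), this shows that $\kappa_2\le C$ for the vector $\phi$. Apply the second part of Lemma 4 to $\phi$, with $n=2KN$, and add back $\psi-\phi$. We get
$$\|W_\omega(f)\psi\|\le CN^{(j-1)/2}\|f\|\qquad(f\in\Lambda^{2j}\mathcal V,\ j\ge1).$$
Finally, (7), (14) and $\|g\|\le e^{1/8}$ give
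$$|\langle\Phi,W_0(h)\Psi\rangle-\omega(W_0(h))|\le C\sum_{j=1}^kN^{(j-1)/2}N^{(k-j)/2}\|h\|.\qquad∎$$

### 3.2 Proof of Theorem 1(a)

By approximating $\rho$ in trace norm and increasing $C_k$ by $1$, we may assume $d<\infty$. Put $\varepsilon_k=C_kN^{(k-1)/2}$, with the constants of Proposition 5.

Consider the tuples $(\int\Gamma^{(k)}_\omega d\mu+R_k)_{1\le k\le N}$, where $\mu$ is finitely supported on $\mathcal Q_N$ and $R_k$ is self-adjoint with $\|R_k\|_2\le\varepsilon_k$. They form a compact convex set. Suppose it does not contain $(\Gamma^{(k)}_\rho)_k$. By separation there are self-adjoint $A_k$ such that $H=\sum_k\hat A_k$ satisfies
$$\rho(H)>\max_{\omega\in\mathcal Q_N}\omega(H)+\sum_k\varepsilon_k\|A_k\|_2.$$
Let $\Psi$ be a unit eigenvector for the largest eigenvalue $E$ of $H$ on $\Lambda^N\mathfrak h$. Proposition 5 gives
$$\rho(H)\le E=\langle\Phi,H\Psi\rangle\le\omega(H)+\sum_k\varepsilon_k\|A_k\|_2,$$
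a contradiction. ∎

### 3.3 States without a fixed particle number

Let $d<\infty$ and let $\Psi$ be any unit vector of $\mathcal F$. Step 1 and (14) still hold. Step 3 is unnecessary, because Lemma 4 applies to $\psi$ itself with $n=d$. Run the separation argument with arbitrary even self-adjoint Hamiltonians. It shows that for every state $\rho$ there is a mixture $\mu$ of quasi-free states with
$$\Big|\rho(W_0(h))-\int\omega(W_0(h))\,d\mu\Big|\le C_kd^{(k-1)/2}\|h\|\qquad(h\in\Lambda^{2k}\mathcal V,\ k\ge1).\tag{15}$$
For $k=2$ this is a normal-ordered form of Parekh's bound, up to the constant.

To recover [6], let $\rho$ be a permutation-invariant state of $\mathrm{CAR}(\mathbb N)$. Let $X$ be a normal-ordered monomial of degree $r$, supported on $s\ge\lceil r/2\rceil$ sites. Its average over the permutations of $d$ sites is $W_0(h)$ with $\|h\|\le\binom ds^{-1/2}$.

If $r$ is odd, Lemma 4 gives $\rho(X)=O(d^{-1/2})$. If $r$ is even, the error in (15) is $O(d^{-1/2})$. By (5), a contraction between two distinct random sites has mean square $O(1/d)$. So, up to $O(d^{-1/2})$, the number $\omega(W_0(h))$ equals the value of $X$ in the even product state with occupation $\omega(\mathcal N)/d$. Letting $d\to\infty$ along a subsequence represents $\rho$ as a mixture of these product states.

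## 4. Density matrices of quasi-free states

Let $\omega\in\mathcal Q_N$. Put $\gamma=\Gamma^{(1)}_\omega$ and $\delta=N-\operatorname{Tr}\gamma^2$. Define $\alpha\in\Lambda^2\mathfrak h$ by $\langle\varphi,\alpha\rangle=\omega(a(\varphi))$, and put $\alpha_j=\alpha^j/j!$.

Since $\|m\|^2=\operatorname{Tr}\gamma^2+2\|\alpha\|^2$, inequality (5) gives $2\|\alpha\|^2\le\delta\le N$. The normal form $\alpha=\sum c_iv_{2i-1}\wedge v_{2i}$, with $(v_i)$ orthonormal, then gives
$$\|\alpha_j\|^2\le\frac{\|\alpha\|^{2j}}{j!}\le\frac{(N/2)^j}{j!}.\tag{16}$$
Wick's rule reads
$$\Gamma^{(k)}_\omega=\sum_{0\le j\le k/2}a^*(\alpha_j)\,\gamma^{\wedge(k-2j)}\,a(\alpha_j).\tag{17}$$
Since $0\le\gamma\le1$, it follows that
$$\operatorname{Tr}\Gamma^{(k)}_\omega\le CN^k,\qquad\Gamma_\omega^{(2j)}\le|\alpha_j\rangle\langle\alpha_j|+CN^{j-1}.\tag{18}$$
These statements and the next lemma extend to $d=\infty$ by restriction to finitely many modes.

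**Lemma 6.** For $k\ge2$,
$$\|\Gamma^{(k)}_\omega\|_2^2\le\frac{N^k}{k!}\Big(1-\frac\delta{2N}\Big)+CN^{k-1}.$$

*Proof.* The functional $h\mapsto\omega(W_0(h))$ on $\Lambda^{2k}\mathcal V$ is the form $m^k/k!$. The matrix $\Gamma_\omega^{(k)}$ is its component with $k$ creation and $k$ annihilation indices. Let $m_\theta$ be the gauge transform of $m$ in which $\alpha$ is replaced by $e^{\mathrm i\theta}\alpha$. Then
$$\|\Gamma_\omega^{(k)}\|_2^2=\int_0^{2\pi}\frac{\langle m^k,m_\theta^k\rangle}{k!^2}\,\frac{d\theta}{2\pi}.$$
Let $M$ and $M_\theta$ be the matrices of $m$ and $m_\theta$. The standard Pfaffian overlap identity is
$$\sum_kt^k\frac{\langle m^k,m_\theta^k\rangle}{k!^2}=\det(1+tM^*M_\theta)^{1/2}=\exp\sum_{j\ge1}\frac{(-1)^{j-1}t^jp_j}j,$$
where $p_j=\frac12\operatorname{Tr}(M^*M_\theta)^j$. Both matrices have operator norm at most $1$ and squared Hilbert–Schmidt norm at most $2N$. Hence $|p_j|\le N$, and the coefficient of $t^k$ is $p_1^k/k!+O(N^{k-1})$.

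Now $p_1=N-\delta+2\|\alpha\|^2\cos\theta$ and $p_1^k\le N^{k-2}p_1^2$. The average of $p_1^2$ is at most $(N-\delta)^2+\delta^2/2\le N(N-\delta/2)$. ∎

*Proof of Theorem 1(b).* Take $p=\lfloor N/4\rfloor$ disjoint blocks of four modes. Put block $b$ in the state $(u_{b1}\wedge u_{b2}+u_{b3}\wedge u_{b4})/\sqrt2$, and fill $N-2p$ further modes. Let
$$Y_{b,J}=a_{b1}^*a_{b2}^*a_{b4}a_{b3}\prod_{j\in J}a_j^*a_j,\qquad\hat A=\sum_{b,J}(Y_{b,J}+Y_{b,J}^*),$$
where $J$ runs over the $(k-2)$-subsets of the filled modes. With $T=p\binom{N-2p}{k-2}$, we have $\rho(\hat A)=T$ and $\|A\|_2^2=2T$.

For quasi-free $\omega$, the number $\omega(Y_{b,J})$ is the Pfaffian of the matrix of contractions $\omega(xy)=\frac12\omega([x,y])+\frac12\{x,y\}$. Since $\|S\|\le1$, the four rows belonging to block $b$ have norm at most $\frac12$. The other rows have norm at most $1$. Hadamard's inequality gives $|\omega(Y_{b,J})|\le\frac14$, so $\omega(\hat A)\le T/2$. The distance in (1) is therefore at least $\sqrt{T/8}\ge c_kN^{(k-1)/2}$. ∎

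*Proof of Theorem 1(c).* It suffices to treat a single $\omega\in\mathcal Q_N$. Let $q$ be its random particle number and $\rho_q$ its normalized $q$-particle block, so that $\Gamma_\omega^{(k)}=\mathbb E\,\Gamma^{(k)}_{\rho_q}$. By (17) and (18), $\operatorname{Var}q=\delta+2\|\alpha\|^2\le2N$ and $\mathbb Eq^k\le CN^k$.

If $q\ge N$, replace $\rho_q$ by its $N$-particle marginal. This multiplies $\Gamma^{(k)}$ by $\binom Nk/\binom qk\ge1-k(q-N)/N$.

If $q<N$, approximate $\rho_q$ on finitely many modes. Then add $N-q$ particles in the maximally mixed state on a large number of new modes. This changes each $\Gamma^{(k)}$ arbitrarily little in Hilbert–Schmidt norm.

By (10) and Cauchy–Schwarz, the total error is at most
$$1+CN^{-1}\,\mathbb E\big(|q-N|\,q^{k/2}\big)\le CN^{(k-1)/2}.\qquad∎$$

## 5. The Johnson scheme and the two-particle conjecture

### 5.1 Positivity

Let $k\le l$. Let $V$ be a Hilbert-space-valued tensor in $k+l$ variables, antisymmetric in the first $k$ and in the last $l$. Let $\sigma_r$ exchange $r$ variables of the first group with $r$ of the second. The number $t_r=\langle V,\sigma_rV\rangle$ is real.

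Let $S_{k+l}$ act on tensors by permuting the variables and multiplying by the sign of the permutation. Under this action $V$ is fixed by $S_k\times S_l$. So there is an equivariant map $\mathsf T$, defined on functions on the $k$-subsets of $\{1,\dots,k+l\}$, with $\mathsf T\delta_{\{1,\dots,k\}}=V$. Its Gram matrix is
$$\mathsf T^*\mathsf T=\sum_r(-1)^rt_r\mathsf A_r,$$
where $\mathsf A_r(I,J)$ is the indicator of $|I\setminus J|=r$.

We recall the spectral theory of these matrices [7]. They have common eigenspaces $E_0,\dots,E_k$, which are irreducible representations of $S_{k+l}$. The sum $E_0\oplus\dots\oplus E_i$ is isomorphic to the permutation representation on $i$-subsets. The eigenvalue of $\sum_r(-z)^r\mathsf A_r$ on $E_i$ is
$$Q_i(z)=(1+z)^i\sum_h\binom{k-i}h\binom{l-i}h(-z)^h.$$
Consequently the eigenvalues of the Gram matrix are
$$\lambda_i(V)=\sum_rt_r\,[z^r]Q_i(z)\ge0\qquad(0\le i\le k).\tag{19}$$
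The space $E_0$ consists of the constants, so $\|\mathsf T\mathbf 1\|^2=\binom{k+l}k\lambda_0(V)$.

### 5.2 Proof of Theorem 2(a)

By convexity we may assume that $\rho$ is a pure state $\Psi$. This reduction also covers the equality case, since $\|\cdot\|_2^2$ is strictly convex and a Slater determinant is determined by its $\Gamma^{(k)}$.

The case $N=2$ is trivial. For $N=3$, the operators $\Gamma^{(2)}$ and $\Gamma^{(1)}\le1$ have the same nonzero eigenvalues. This gives the bound, with equality exactly when $\Gamma^{(1)}$ is a projection, that is, when $\Psi$ is a Slater determinant. Assume now that $N\ge4$.

Regard $\Psi$ as an antisymmetric function of $N$ variables. Let $A$ be a self-adjoint Hilbert–Schmidt operator on $\Lambda^2\mathfrak h\subset\mathfrak h\otimes\mathfrak h$. For $c=0,1,2$, contract $c$ variables of $A$ with $\Psi$:
$$V_c(x_1,x_2,z_1,\dots,z_{N-c};y_{c+1},\dots,y_2)=\sum_{y_1,\dots,y_c}A(x_1,x_2;y_1,y_2)\,\Psi(y_1,\dots,y_c,z_1,\dots,z_{N-c}).$$
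Section 5.1 applies with $k=2$ and $l=N-c$. The uncontracted $y$ variables index the Hilbert space of values. Put $t_{cr}=\langle V_c,\sigma_rV_c\rangle$. Explicitly,
$$t_{cr}=\sum A(x,v;y,w)\,\overline{A(x',v;y',w)}\;\Psi(y,x',z)\,\overline{\Psi(y',x,z)}.$$
Here $x,x'$ are $r$-tuples and $y,y'$ are $c$-tuples. The tuples $v,w,z$ have lengths $2-r$, $2-c$ and $N-r-c$.

The key fact is the symmetry
$$t_{cr}=t_{rc}.$$
To see it, write the sum for $t_{rc}$ with the names $(x,x',v)$ and $(y,y',w)$ interchanged. Use $A(y,w;x,v)=\overline{A(x,v;y,w)}$, and reorder the variables in both factors $\Psi$; the two signs cancel. The result is $\overline{t_{cr}}=t_{cr}$.

By (19) and this symmetry, the following numbers $\lambda_{ci}=\lambda_i(V_c)$ are nonnegative:
$$\begin{aligned}
\lambda_{00}&=t_{00}-2N\,t_{01}+\tbinom N2t_{02},&
\lambda_{01}&=t_{00}-(N-2)t_{01}-(N-1)t_{02},\\
\lambda_{10}&=t_{01}-2(N-1)t_{11}+\tbinom{N-1}2t_{12},&
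\lambda_{12}&=t_{01}+2t_{11}+t_{12},\\
\lambda_{20}&=t_{02}-2(N-2)t_{12}+\tbinom{N-2}2t_{22},&
\lambda_{21}&=t_{02}-(N-4)t_{12}-(N-3)t_{22}.
\end{aligned}$$
Comparing the coefficients of the six variables $t_{cr}$ verifies the identity
$$t_{00}-\lambda_{20}=\frac{(N-2)\lambda_{00}+N^2\lambda_{01}}{(N-1)(N+2)}+(N-2)\Big(\frac{\lambda_{10}}{N-1}+\lambda_{12}+\frac{\lambda_{21}}2\Big).\tag{20}$$
Hence $\lambda_{20}\le t_{00}=\|A\|_2^2$.

For $V_2=A_{12}\Psi$ we have $\mathsf T\mathbf 1=\sum_{i<j}A_{ij}\Psi=\hat A\Psi$. Therefore
$$\big(\operatorname{Tr}A\Gamma^{(2)}\big)^2\le\|\hat A\Psi\|^2=\binom N2\lambda_{20}\le\binom N2\|A\|_2^2.$$
Taking $A=\Gamma^{(2)}$ proves (2).

If equality holds, (20) forces $\lambda_{00}=\lambda_{01}=0$. Eliminating $t_{02}$ gives
$$\operatorname{Tr}A^2=t_{00}=Nt_{01}=\operatorname{Tr}\big(A^2(\Gamma^{(1)}\otimes1)\big).$$
Since $\Gamma^{(1)}\le1$, it follows that $((1-\Gamma^{(1)})\otimes1)\Gamma^{(2)}=0$. A partial trace shows that $\Gamma^{(1)}$ is a projection, so $\Psi$ is a Slater determinant. ∎

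### 5.3 Proof of Theorem 2(c)

Again assume $\rho$ is pure. Take $V=\Psi\otimes\Psi$, with two groups of $N$ variables. Then $t_r=\|\Gamma^{(r)}\|_2^2/\binom Nr^2$, and $\mathsf T^*\mathsf T$ is positive semidefinite with unit diagonal.

For $z\ge0$ we have
$$Q_i(z)=(1+z)^NP_{N-i}\Big(\frac{1-z}{1+z}\Big)\le(1+z)^N,$$
where $P_n$ is the Legendre polynomial. Taking the normalized trace of $\mathsf T^*\mathsf T\sum_r(-z)^r\mathsf A_r$ gives
$$\sum_{r=0}^Nz^r\|\Gamma^{(r)}\|_2^2\le(1+z)^N.$$
For $k<N$ choose $z=k/(N-k)$. By the standard Stirling bound for binomial coefficients,
$$\|\Gamma^{(k)}\|_2^2\le\frac{N^N}{k^k(N-k)^{N-k}}\le\sqrt{8k}\binom Nk.$$
The case $k=N$ is trivial. ∎

## 6. Proof of Theorem 2(b)

Fix $k\ge2$. Let $\Psi$ be a pure state such that $\Gamma=\Gamma^{(k)}_\Psi$ satisfies $\|\Gamma\|_2^2\ge\binom Nk$. It suffices to show that $\Psi$ is a Slater determinant when $N$ is large. All $o(1)$ terms below depend only on $k$ and $N$.

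**Step 1: most particles occupy $N$ fixed orbitals.** Test (1) against $\Gamma$ and use (10). This gives $\omega\in\mathcal Q_N$ with
$$\operatorname{Tr}\Gamma\Gamma_\omega^{(k)}\ge\|\Gamma\|_2^2-CN^{k-1/2}.$$
By Lemma 6,
$$\|\Gamma-\Gamma^{(k)}_\omega\|_2^2\le\|\Gamma_\omega^{(k)}\|_2^2-\|\Gamma\|_2^2+CN^{k-1/2}\le CN^{k-1/2}-\frac{N^{k-1}\delta}{2\,k!}.$$
Hence $\delta\le C\sqrt N$ and $\|\Gamma-\Gamma_\omega^{(k)}\|_2\le CN^{k/2-1/4}$.

Let $s_1\ge s_2\ge\cdots$ be the eigenvalues of $\Gamma^{(1)}_\omega$, and let $P$ project onto the first $N$ eigenvectors. Put $\delta'=\sum_{i\le N}(1-s_i)=\sum_{i>N}s_i$. Then
$$\delta=\sum_is_i(1-s_i)\ge s_N\delta'+(1-s_N)\delta'=\delta'.$$
For numbers $x_i\in\{0,1\}$ and $|I|=k$ we have $1-\sum_I(1-x_i)\le\prod_Ix_i\le\frac1k\sum_Ix_i$. Apply this to the occupation numbers of these $N$ orbitals and sum over $I$:
$$\operatorname{Tr}P^{\wedge k}\Gamma_\omega^{(k)}\ge\binom Nk\Big(1-\frac{k\delta}N\Big),\qquad\operatorname{Tr}P^{\wedge k}\Gamma\le\binom Nk\frac{\operatorname{Tr}P\Gamma^{(1)}_\Psi}N.$$
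The two left sides differ by at most $CN^{k-1/4}$. So $N-\operatorname{Tr}P\Gamma_\Psi^{(1)}\le CN^{3/4}$.

Now choose the basis $(u_i)$ so that it diagonalizes $\Gamma^{(1)}_\Psi$, with eigenvalues $n_i$, and so that $n_1\ge\dots\ge n_N$ are the $N$ largest. Then
$$\nu:=\sum_{i\le N}(1-n_i)\le CN^{3/4}.$$
If $\nu=0$, then $\Psi$ is a Slater determinant. We assume $\nu>0$ and derive a contradiction.

**Step 2: counting excitations.** Let $J$ be a random $N$-set with law $|\langle u_J,\Psi\rangle|^2$. Write $[N]=\{1,\dots,N\}$ and $q=|J\setminus[N]|$, so that $\mathbb Eq=\nu$. Put
$$\theta=\mathbb E\min(q,N^{9/10}),\qquad y=\mathbb E(\mathbf 1_J-\mathbf 1_{[N]}).$$
Thus $y_i=n_i-\mathbf 1_{i\le N}$. Since $q\le N$, we have $\nu\le N^{1/10}\theta$. Therefore $\theta>0$ and
$$\nu+\nu^2=o(N)\,\theta.\tag{21}$$

For every $J$,
$$\langle y,\mathbf 1_J-\mathbf 1_{[N]}\rangle\le qn_N+q(1-n_N)=q.$$
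Averaging gives $\|y\|^2\le\nu$. By Cauchy–Schwarz, the same inner product is then at most $\sqrt{2N\nu}$, which is at most $N^{9/10}$ for large $N$. Averaging the smaller of these two bounds gives
$$\|y\|^2\le\theta.\tag{22}$$

Let $\Gamma_0$ be the $k$-particle density matrix of the Slater state $\sigma$ with orbitals $u_1,\dots,u_N$. Then
$$\binom Nk-\operatorname{Tr}\Gamma_0\Gamma=\mathbb E\sum_{i=1}^q\binom{N-i}{k-1}\ge(1-o(1))\binom N{k-1}\theta.\tag{23}$$

**Step 3: expansion around the Slater state.** Let $A$ be an operator on $\Lambda^k\mathfrak h$ involving finitely many of the $u_i$. Expand $\hat A$ by (7), with $\sigma$ in place of $\omega$, and take the expectation in $\Psi$. This gives a decomposition $\Gamma=\Gamma_0+\Gamma_1+R$, corresponding to the constant term, the term $j=1$, and the terms $j\ge2$.

The operator $\Gamma_1$ is diagonal in the basis $(u_I)$, with entries $\sum_{i\in I}y_i\mathbf 1_{I\setminus\{i\}\subset[N]}$. By (21) and (22),
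$$\|\Gamma_1\|_2^2\le\binom N{k-1}\|y\|^2+\binom{N-2}{k-2}\nu^2\le(1+o(1))\binom N{k-1}\theta.$$

To bound $R$, interchange $a_i$ and $a_i^*$ for $i\le N$. Then $\sigma$ becomes the vacuum, and the component $\Psi_q$ of $\Psi$ with $|J\setminus[N]|=q$ has $2q$ particles. For $f\in\Lambda^{2j}\mathcal V$, Lemma 4 gives
$$\|W_\sigma(f)\Psi_q\|\le C(1+q)^{j/2}\|f\|\,\|\Psi_q\|.$$
If $d=\infty$, the lemma is applied on the finitely many modes involved.

The matrix element $\langle\Psi_{q'},W_\sigma(f)\Psi_q\rangle$ vanishes if $|q-q'|>j$ or if $q=q'=0$. The terms in which exactly one of $q,q'$ is zero contribute at most $C\sqrt\nu\,\|f\|$. So for $j\ge2$,
$$|\langle\Psi,W_\sigma(f)\Psi\rangle|\le C\big(\sqrt\nu+\mathbb Eq^{j/2}\big)\|f\|\le CN^{j/2-1}(\sqrt\nu+\nu)\|f\|.$$
With the bound on $h_j$ in (7), and then (21), this gives
$$\|R\|_2^2\le CN^{k-2}(\nu+\nu^2)=o(N^{k-1})\,\theta.$$

Thus $\|\Gamma-\Gamma_0\|_2^2\le(1+o(1))\binom N{k-1}\theta$. Combining this with (23),
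$$\|\Gamma\|_2^2-\binom Nk=\|\Gamma-\Gamma_0\|_2^2-2\Big(\binom Nk-\operatorname{Tr}\Gamma_0\Gamma\Big)\le(-1+o(1))\binom N{k-1}\theta.$$
The right side is negative for $N\ge N_0(k)$, a contradiction. ∎

## 7. Proof of Theorem 3

Put $l=N-k$. Since $\langle\varphi,\Gamma^{(k)}_\Psi\varphi\rangle=\|a(\varphi)\Psi\|^2$, we have
$$\sup_\rho\|\Gamma^{(k)}_\rho\|_{\rm op}=\sup\|\varphi\wedge\beta\|^2,$$
where the supremum is over unit vectors $\varphi\in\Lambda^k\mathfrak h$ and $\beta\in\Lambda^l\mathfrak h$.

For even $k,l,d$, call the normalized pair $(\eta^{k/2},\eta^{l/2})$ the *Yang pair*. Since $\|\eta^j/j!\|^2=\binom{d/2}j$, its value of $\|\varphi\wedge\beta\|^2$ is the right side of (3).

For unit forms $\varphi,\beta$ of any degrees $k\le l$, put $g_r=\operatorname{Tr}\Gamma^{(r)}_\varphi\Gamma^{(r)}_\beta\ge0$. The tensor $V=\varphi\otimes\beta$ has $t_r=g_r\big/\big(\binom kr\binom lr\big)$. The case $i=0$ of (19) is then Sasaki's formula [16]:
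$$\|\varphi\wedge\beta\|^2=\lambda_0(\varphi\otimes\beta)=\sum_{r=0}^k(-1)^rg_r.\tag{24}$$

### Proof of (a)

**Step 1: odd eigenvalues vanish for powers of $\eta$.** Let $1\le p\le p'$. We claim that $\lambda_i(\eta^p\otimes\eta^{p'})=0$ for odd $i\le2p$.

Put $n=p+p'$. Under the signed action of Section 5.1, the tensor $\eta^{\otimes n}$ is fixed by the group $K=S_2\wr S_n$ that preserves its $n$ pairs of variables. The tensor $\eta^p\otimes\eta^{p'}$ lies in the $S_{2n}$-module generated by $\eta^{\otimes n}$. Every irreducible constituent of this module has a nonzero $K$-fixed vector, namely the projection of the generator.

For $i\le n$, the group $K$ has $\lfloor i/2\rfloor+1$ orbits on $i$-subsets. So the $K$-fixed subspace of $E_i$ has dimension $\lfloor i/2\rfloor-\lfloor(i-1)/2\rfloor$, which is zero for odd $i$. Hence $\mathsf T$ vanishes on $E_i$, proving the claim.

**Step 2: particle–hole duality.** Put $\tilde\beta=a(\beta)\,u_1\wedge\dots\wedge u_d$. This is a unit form of degree $\tilde l=d-l$. If $\beta$ is a multiple of a power of $\eta$, then so is $\tilde\beta$.

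Let $\tilde g_r$ be the numbers $g_r$ for the pair $(\varphi,\tilde\beta)$. With $\varphi_I=a(u_I)\varphi$, we have
$$\Gamma_\varphi^{(r)}=\sum_{|I|=k-r}|\varphi_I\rangle\langle\varphi_I|,\qquad\sum_{|I|=k-r}\Gamma_{\varphi_I}^{(j)}=\binom{k-j}{r-j}\Gamma_\varphi^{(j)}.$$
Also $\|a(\varphi_I)\tilde\beta\|=\|\varphi_I\wedge\beta\|$. So (24) gives
$$\tilde g_r=\sum_{|I|=k-r}\|\varphi_I\wedge\beta\|^2=\sum_{j\le r}(-1)^j\binom{k-j}{r-j}g_j.\tag{25}$$
The linear map $g\mapsto\tilde g$ is an involution.

**Step 3: the leading terms of the constraints.** Let $s<k$ be odd. Reading off the top power of $l$ in each coefficient of $Q_{k-s}$, we find that the coefficient of $g_r$ in $\binom ks\lambda_{k-s}(\varphi\otimes\beta)$ is
$$\begin{cases}(-1)^r\binom{k-r}{s-r}+O(l^{-1}),&r\le s,\\-(s+1)^2/l+O(l^{-2}),&r=s+1,\\O(l^{s-r}),&r\ge s+2.\end{cases}$$
The same holds for $\varphi\otimes\tilde\beta$, with $\tilde g_r$ and $\tilde l$ in place of $g_r$ and $l$.

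Define $L$ by $1/L=1/l+1/\tilde l$. Put $\tau=L/l\in[0,1]$ and $x_r=L^{-\lfloor r/2\rfloor}g_r$. Below, $O(L^{-1})$ denotes a linear form in $x_0,\dots,x_k$ whose coefficients depend only on $k,l,d$ and are bounded by $C_k/L$. By (25),
$$L^{-h}\tilde g_{2h}=x_{2h}+O(L^{-1}),\qquad L^{-h}\tilde g_{2h+1}=(k-2h)x_{2h}-x_{2h+1}+O(L^{-1}).$$
For $s=2h+1$ with $0\le h<k/2$, we obtain two nonnegative quantities:
$$\begin{aligned}
F_h&:=L^{-h}\tbinom ks\lambda_{k-s}(\varphi\otimes\beta)=(k-2h)x_{2h}-x_{2h+1}-\tau(2h+2)^2x_{2h+2}+O(L^{-1}),\\
\tilde F_h&:=L^{-h}\tbinom ks\lambda_{k-s}(\varphi\otimes\tilde\beta)=x_{2h+1}-(1-\tau)(2h+2)^2x_{2h+2}+O(L^{-1}).
\end{aligned}$$
By (24), the quantity to be maximized is $L^{-k/2}\|\varphi\wedge\beta\|^2=x_k+O(L^{-1})$.

**Step 4: an exact certificate.** Drop the $O(L^{-1})$ terms for a moment. The system can then be solved recursively:
$$x_{2h+2}=\frac{(k-2h)x_{2h}-F_h-\tilde F_h}{(2h+2)^2},\qquad x_{2h+1}=\tilde F_h+(1-\tau)(2h+2)^2x_{2h+2}.$$
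So $x_0,F_h,\tilde F_h$ form a basis of the linear forms in $x_0,\dots,x_k$, with inverse matrix bounded uniformly in $\tau\in[0,1]$. In the expansion of $x_k$ in this basis, every $F_h$ and $\tilde F_h$ has a strictly negative coefficient depending only on $k$.

Invertibility and these strict signs survive perturbations of size $C_k/L$ once $L\ge L_0(k)$. We therefore have an exact identity
$$L^{-k/2}\|\varphi\wedge\beta\|^2=c\,x_0-\sum_h\big(w_hF_h+\tilde w_h\tilde F_h\big),\qquad w_h,\tilde w_h>0,$$
whose coefficients do not depend on $\varphi$ or $\beta$.

Here $x_0=1$ and $F_h,\tilde F_h\ge0$. Since $k-s$ is odd, Steps 1 and 2 show that all the $F_h$ and $\tilde F_h$ vanish for the Yang pair. The Yang pair is therefore a maximizer. As $L\ge\frac12\min(l,\tilde l)$, this proves (3).

The dimension-free bound follows by enlarging $d$ and letting $d\to\infty$. ∎

### Proof of (b)

For the lower bound, take $\varphi=\eta^{\lfloor k/2\rfloor}$ and $\beta=\eta^{\lfloor l/2\rfloor}$. If $k$ or $l$ is odd, multiply the corresponding form by an additional orbital, used nowhere else. After normalization, $\|\varphi\wedge\beta\|^2$ tends as $d\to\infty$ to
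$$\binom{j+\lfloor l/2\rfloor}j=\frac{(N/2)^j}{j!}\big(1+O(1/N)\big).$$

For the upper bound, the case $k=1$ is the Pauli principle. If $k=2j$, the bound follows directly from (1), (18) and (16).

Let $k=2j+1\ge3$. Apply (24) to a unit form $\varphi\in\Lambda^k\mathfrak h$ and a unit vector $\Psi\in\Lambda^N\mathfrak h$. Its left side is nonnegative, and so are all the $g_r$. Using (10) for the lower-order terms,
$$\langle\varphi,\Gamma^{(k)}_\Psi\varphi\rangle=g_k\le g_{2j}+g_{2j-2}+\dots+g_0\le g_{2j}+CN^{j-1}.$$
By (1) and (18),
$$g_{2j}\le\sup_{\omega\in\mathcal Q_N}\langle\alpha_j,\Gamma_\varphi^{(2j)}\alpha_j\rangle+CN^{j-1/2}.$$
Finally, by (16),
$$\langle\alpha_j,\Gamma^{(2j)}_\varphi\alpha_j\rangle=\sup_{u\in\mathfrak h,\ \|u\|=1}|\langle\alpha_j\wedge u,\varphi\rangle|^2\le\|\alpha_j\|^2\le\frac{(N/2)^j}{j!}.\qquad∎$$
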